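# The quantum Heisenberg dynamics is not asymptotically abelian in dimensions two and three

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1984 Simon asked whether the dynamics of the multidimensional quantum Heisenberg model is asymptotically abelian. We prove that it is not, for every spin and every dimension $d\le3$. There are fixed local unitaries $u$ for which $\|[\tau_t(u),u]\|$ stays arbitrarily close to its maximal value $2$ at all large times. The proof uses slowly ramped rotations to build an unstable spin spiral and to follow its quantum fluctuations until a fixed finite set of spins can detect them.

## 1. The problem and the result

Place a spin $S_x$ of size $S\in\{\frac12,1,\dots\}$ at each site of $\mathbb Z^d$, and put $s_x=S_x/S$. Let $\tau_t$ be the dynamics on the quasi-local algebra generated by the nearest-neighbour Hamiltonian
$$H=S\sum_{\langle xy\rangle}(1-s_x\cdot s_y).$$
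The dynamics is *asymptotically abelian* if $\|[\tau_t(A),B]\|\to0$ as $|t|\to\infty$ for all $A,B$. Hypotheses of this type underlie much of the algebraic theory of stability and return to equilibrium [5]. Problem 2C of Simon's list [15] asks to prove or disprove the property for the multidimensional Heisenberg model.

**Theorem.** *Let $d\in\{1,2,3\}$ and let $S$ be arbitrary. For every $\epsilon_0>0$ there are a finite cube $\Lambda$ and an angle $\theta_0$ such that $u=\exp(i\theta_0\sum_{x\in\Lambda}S^3_x)$ satisfies*
$$\liminf_{|t|\to\infty}\|[\tau_t(u),u]\|\ge2-\epsilon_0 .$$

Thus norm asymptotic abelianness fails along every sequence of times, even on the subalgebra invariant under rotations about the third axis. Rescaling or reversing time gives the theorem for every nonzero coupling of either sign. A uniform field along the third axis does not change $\tau_t(u)$.

The theorem does not cover $d\ge4$, and it does not address weaker, state-dependent notions of asymptotic abelianness.

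**Previous results.** Commutators decay outside a light cone [11]. Inside it, Ampelogiannis and Doyon [1] proved a time-averaged, state-dependent form of asymptotic abelianness along almost every space-time ray. The XY chain can be analysed through free fermions [2], and there the even subalgebra can be asymptotically abelian.

Narnhofer's preprint [13] announces that no lattice dynamics of the present kind is asymptotically abelian on the full algebra. I do not think its argument establishes this. It uses the tracial Liouvillian $L$ and the projection $P$ onto observables acting trivially at the origin, and it needs $PL(1-P)LP$ not to have an infinite-dimensional kernel. But this operator annihilates every observable supported away from the origin and its neighbours. The preprint also expressly leaves subalgebras open. I know of no earlier proof for the isotropic model with $d\ge2$.

**Method.** Bachmann and Nachtergaele [4] construct the excess spin of a half-chain from rotations whose angle is ramped slowly to zero, a relative of the twist in [12]. The ramp costs only a second-order amount, so the action of the rotation on state vectors can be identified. We use such rotations in three ways: to prepare a spiral, as approximate Weyl operators for its fluctuations, and to couple the spins to an auxiliary pointer.

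Spirals are linearly unstable [3, 9]. We show that the local magnetization at a late time $T$ records one quadrature of the initial fluctuations, while at time $-T$ it records the conjugate quadrature. The two records cannot commute. That saddle points make commutators grow is a known semiclassical mechanism [16]. The difficulty is to control it at fixed spin, in infinite volume, up to the Ehrenfest time. The classical limits in [7] are instead of large-spin or mean-field type.

We also borrow the modulated energy method [6], Grenier's high-order approximate solutions [8], von Neumann's measurement model, and Bohm's construction of trajectories from a probability current.

## 2. Notation

Rescale the lattice to $\varepsilon\mathbb Z^d$ and put
$$\hbar=\varepsilon^d,\qquad \int_\varepsilon F=\hbar\sum_xF(x),\qquad |f|_\varepsilon^2=\int_\varepsilon|f|^2,\qquad s(f)=\int_\varepsilon f\cdot s .$$
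Then $|f|_\varepsilon\le C(\|f\|_{L^2}+\varepsilon\|f\|_{H^2})$ and
$$[s(f),s(f')]=\tfrac{i\hbar}{S}\,s(f\times f').\tag{1}$$
The unitary $e^{is(f)}$ rotates the spin at $x$ by the angle $\hbar|f(x)|/S$.

We work in the GNS space of the state with all spins along $e_1$, and write $\psi_t=e^{-itH/\varepsilon^2}\psi$. The operators
$$E=\hbar\varepsilon^{-2}\sum_{\langle xy\rangle}(1-s_x\cdot s_y),\qquad G=E+\mu\int_\varepsilon(1-s^1)$$
are conserved. All vectors below lie in the domain of $G$. For operators put $\dot A=i[H/\varepsilon^2,A]+\partial_tA$. Then $\dot s_x=\varepsilon^{-2}\sum_{y\sim x}s_x\times s_y$, so
$$V(f):=i[H/\varepsilon^2,s(f)]=\hbar\varepsilon^{-2}\sum_{\langle xy\rangle}(f(x)-f(y))\cdot(s_x\times s_y).$$

The scales are
$$R=\hbar^{-\eta},\quad t_0=\gamma\log\tfrac1\hbar,\quad \beta=\hbar^{1/2-\gamma/8},\quad j=\hbar^{1/2-\gamma/4},\quad j_0=R^d\hbar^{2/3}.$$
The fluctuation amplitude $\delta(t)$ and the final time $T$ are defined by
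$$\delta(t)^2=c_0\hbar e^t(1+t)^{-1/2},\qquad\delta(T)=\delta .$$
In particular $T=O(\log R)$.

**Order of constants.** The constants $\mu,\lambda,c_0$ below and $\gamma=1/(20\lambda+20)$ depend only on $d,S$. We then choose, in order, a large even integer $p$, a small $\eta$, a large integer $\nu$, a large $M$, a small $\delta$, and a large cube $\Lambda$. Finally $\varepsilon\to0$, and $o(1)$ refers to this limit.

Exponents in $R^C$ depend only on $d,S$. Multiplicative constants $C$ may also depend on $p,\eta,\nu$, except in Section 3. Dependence on $M$ is written $C_M$.

Let $B_r$ be the ball of radius $r$ about $0$. Fix a smooth radial cutoff $0\le\chi\le1$ equal to $1$ on $B_3$ and supported in $B_4$. Put
$$\mathcal A=1-\Delta+|x|^2/R^2,\qquad\|f\|_{(k)}=\|\mathcal A^{k/2}f\|_{L^2}.$$
For integers $k\ge0$ this norm is equivalent, uniformly in $R$, to $\sum_{|\alpha|+|\alpha'|\le k}\|(x/R)^\alpha\partial^{\alpha'}f\|_{L^2}$. Pairings and transposes of classical fields refer to the real $L^2$ product.

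## 3. Energy estimates

A *texture* is a smooth map $n:\mathbb R^d\to\mathbb S^2$ equal to $e_1$ outside $B_{8R}$. It is *admissible* if $|n^3|\le\frac12$ and $|\partial^\alpha n|\le2$ for $1\le|\alpha|\le6$. If it depends on time we also require $|\partial_tn|\le2$.

An admissible texture has the frame $O=(e,e',n)\in SO(3)$, where $e=e_3\times n/|e_3\times n|$ and $e'=n\times e$. Put
$$w_x=s_x-n(x),\quad\tilde s_x=O(x)^Ts_x,\quad u_x=\tilde s_x-e_3,\quad N_x=-u_x^3,\quad h_{xy}=1-\tilde s_x\cdot\tilde s_y,$$
$$K=\hbar\varepsilon^{-2}\sum_{\langle xy\rangle}h_{xy},\qquad N=\int_\varepsilon N_x,\qquad\mathcal E_n=K+N .$$
Let $N'$ be the part of $N$ in $B_{9R}$. Let $w(f)$ and $Q(f)$ be $s(f)$ and $V(f)$ with $s$ replaced by $w$. Let $G[n]$ be $G$ with $s$ replaced by $n$, and let $\Delta_\varepsilon$ be the lattice Laplacian.

With $F=\Delta_\varepsilon n-\mu(n-e_1)$, expansion gives the *modulated energy*
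$$D_n:=G-G[n]+w(F)=\hbar\varepsilon^{-2}\sum_{\langle xy\rangle}(N_x+N_y-w_x\cdot w_y)+\mu N.\tag{2}$$

We use three elementary facts. First, for $x\ne y$, the operator $h_{xy}\ge0$ is comparable to its range projection $P_{xy}$, and its kernel consists of symmetric vectors. Hence a two-site operator $X$ that is odd under exchange satisfies
$$X=P_{xy}X+(1-P_{xy})XP_{xy}.\tag{3}$$
Second, the exchange of $x$ and $y$ moves a vector $\psi$ by at most $2\|P_{xy}\psi\|$. Exchanging along a simple path of length $l$ from $x$ to $y$ therefore gives
$$h_{xy}\le Cl\sum_{\langle zz'\rangle\in\text{path}}h_{zz'}.\tag{4}$$
Third, for real weights $c_y$,
$$\Big|\sum c_y\tilde s_y\Big|^2=\Big(\sum c_y\Big)^2+\frac1S\sum c_y^2-\sum_{y\ne y'}c_yc_{y'}h_{yy'}.\tag{5}$$

**Lemma 1.** *Let $n$ be admissible. For a state $\omega$ put $a=\omega(\mathcal E_n)+j_0$ and $a'=\omega(N')+j_0$.*

(a) *$|\omega(Q(f))|\le C\|\nabla f\|_\infty\,a$. If $f$ is supported in $B_{8R+1}$, then $a$ may be replaced by $\sqrt{aa'}$.*

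(b) *For a suitable $\mu$, we have $\frac12\mathcal E_n-Cj_0\le D_n\le C(\mathcal E_n+j_0)$.*

(c) *Let $\phi\ge0$ be supported in $B_{r_0}$, with $r_0\le1$ and $\int_\varepsilon\phi=1$. Put $\bar u(x)=\int_\varepsilon\phi(\cdot-x)u$. Then $N'\le Cr_0^2K+\int_\varepsilon1_{B_{10R}}|\bar u|^2$.*

(d) *Rotating the spins by $\mathsf R(x)\in SO(3)$ turns $\mathcal E_n$ into an operator bounded by $2\mathcal E_n+C|\mathsf R-1|_\varepsilon^2+C|\nabla_\varepsilon\mathsf R|_\varepsilon^2$. The same holds for $E$.*

*Proof.* It suffices to treat a vector state $\psi$. We first show that for coefficients $|c_{xy}|\le1$ supported in $B_{8R+2}$,
$$\Big|\omega\Big(\frac\hbar\varepsilon\sum_{\langle xy\rangle} c_{xy}\cdot(u_x\times u_y)\Big)\Big|\le C\sqrt{aa'},\qquad\Big|\omega\Big(\hbar\sum_{\langle xy\rangle} c_{xy}u_x^ku_y^l\Big)\Big|\le C\sqrt{aa'}.\tag{6}$$
The components of $u_x\times u_y$ are self-adjoint, odd, and annihilate the vector with $N_x=N_y=0$. By (3), their expectations are at most $C\omega(h_{xy})^{1/2}\omega(N_x+N_y)^{1/2}$. This gives the first bound. Without the support condition it gives the bound $Ca$.

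For the second bound put $b_x=u_x^1+iu_x^2$, so that $b_x^*b_x\le CN_x$. All terms except $b_xb_y$ and its adjoint are bounded by $C\omega(N_x+N_y)$. For $B=\sum c_xb_x$ we have
$$\|B\psi\|^2+\|B^*\psi\|^2\le C\|c\|_{\ell^1}\sum|c_x|\,\omega(N_x)+C\|c\|_{\ell^2}^2.\tag{7}$$

To treat $b_xb_y$ with $y=x+\varepsilon e_i$, we use the Pólya urn flow [10]. Consider the walk on $\mathbb N^d$ that starts at $0$ and steps from $z$ to $z+e_l$ with probability $(z_l+1)/(|z|_1+d)$. After $k$ steps it is uniform on $\{|z|_1=k\}$. Stop it at an independent uniform integer time in $[1/\varepsilon,2/\varepsilon]$. Let $\varpi$ be its final law and $\theta(z,z')$ the probability that it uses the edge $(z,z')$. Then
$$\|\varpi\|_{\ell^2}^2\le C\hbar,\qquad\|\theta\|_{\ell^1}\le\frac2\varepsilon,\qquad\varepsilon^2\|\theta\|_{\ell^2}^2\le C\varepsilon^2\sum_{k\le2/\varepsilon}k^{1-d}\le C\hbar^{2/3}.$$
The last inequality uses $d\le3$. Telescoping gives
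$$b_y=\sum_z\varpi(z)b_{y+\varepsilon z}+\sum_{(z,z')}\theta(z,z')(b_{y+\varepsilon z}-b_{y+\varepsilon z'}),$$
and none of these sites is $x$. By (7), the first sum contributes at most $Ca'$ to (6).

Group the second contribution by bonds $\mathfrak b$. It becomes $\hbar\sum_{\mathfrak b}\omega(B_{\mathfrak b}X_{\mathfrak b})$, where $X_{\mathfrak b}$ is odd and $B_{\mathfrak b}$ is a combination of the $b_x$ with $x\notin\mathfrak b$. By (3) and (7), this is at most
$$C\hbar\sum_{\mathfrak b}\|P_{\mathfrak b}\psi\|\big(\|B_{\mathfrak b}\psi\|+\|B_{\mathfrak b}^*\psi\|\big)\le C\big(\varepsilon^2\omega(K)\big)^{1/2}\big(\varepsilon^{-2}\omega(N')+R^d\|\theta\|_{\ell^2}^2\big)^{1/2}.$$
This proves (6).

For neighbours $x,y$, the matrix $O(x)^TO(y)-1$ is an antisymmetric matrix of size $O(\varepsilon)$ plus $O(\varepsilon^2)$. It vanishes outside $B_{8R+1}$. So (6) gives (a), and also $|\omega(D_n-K-\mu N)|\le C\sqrt{aa'}$ with $C$ independent of $\mu$. Taking $\mu$ large gives (b).

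For (c), write $-2\bar u^3=|\bar u|^2+1-|\bar u+e_3|^2$. Apply (5) and (4), and sum over $x$.

For (d), $h_{xy}$ is invariant under a common rotation of $\tilde s_x$ and $\tilde s_y$. Apply $\|h^{1/2}U\psi\|\le\|h^{1/2}\psi\|+C\|U-1\|$ to the remaining relative rotation $U$. Treat $N_x$ in the same way. ∎

Now let $n$ depend on time. Its Landau–Lifshitz residual is $\operatorname{Res}n=\partial_tn-n\times\Delta n$. We measure it by
$$r(t)=\int\sup_{|y-x|\le1,\ |\alpha|\le2}|\partial^\alpha\operatorname{Res}n(t,y)|\,dx .$$
Identify a tangent field $h$ with $\xi=h\cdot e+i\,h\cdot e'$, so that $n\times$ becomes multiplication by $i$. The linearized equation
$$(\partial_th)^{\rm tan}=n\times(\Delta h+|\nabla n|^2h)\tag{8}$$
then reads
$$\partial_t\xi=\mathcal L_n\xi:=i\Big[(\nabla+iA)^2\xi-A_0\xi+\tfrac12|q|^2\xi-\tfrac12(q\cdot q)\bar\xi\Big].$$
Here $m=n^3$, $\vartheta$ is the azimuth of $n$, $A=m\nabla\vartheta$, $A_0=m\partial_t\vartheta$, and $q_l$ is the complex coordinate of $\partial_ln$.

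Let $U_n(t,t')$ be the propagator. The bracket is a symmetric real-linear operator, so
$$U_n(t,t')^T=i\,U_n(t',t)\,i^{-1}.\tag{9}$$

**Lemma 2.** *For admissible $n(t)$,*
$$|\omega(\dot D_n)|\le C\sqrt{aa'}+Cr,\qquad\text{and hence}\qquad\dot D_n\le\lambda(D_n+Cj_0)+Cr.\tag{10}$$
*If $f(t)=U_n(t_1,t)^Tf(t_1)$ is tangent, then*
$$|\omega(V(f)+s(\partial_tf))|\le R^C\|f(t)\|_{(8)}(a+r).\tag{11}$$

*Proof.* Put $\operatorname{Res}_\varepsilon=\partial_tn-n\times\Delta_\varepsilon n$. For any $f(t)$, the dot derivative of $w(f)$ is
$$w\big(\partial_tf+\Delta_\varepsilon(f\times n)+\Delta_\varepsilon n\times f\big)+Q(f)-\int_\varepsilon f\cdot\operatorname{Res}_\varepsilon.\tag{12}$$
For $f=F$, the argument of $w$ equals $(\Delta_\varepsilon-\mu)\operatorname{Res}_\varepsilon$. Also $\partial_tG[n]=-\int_\varepsilon F\cdot\operatorname{Res}_\varepsilon$. Therefore
$$\dot D_n=Q(F)+w\big((\Delta_\varepsilon-\mu)\operatorname{Res}_\varepsilon\big).$$
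Since $\varepsilon^2R^d\le j_0$, Lemma 1 gives (10).

For (11), we have $s(f)=w(f)$, and (9) gives $f=n\times h$ with $h$ solving (8). Up to the $O(\varepsilon^2)$ discretization error, the argument of $w$ in (12) is then parallel to $n$, and its size is at most $C\|f\|_{C^1}$. Now use $n(x)\cdot w_x=-N_x$ and Lemma 1(a). ∎

## 4. The ramped spiral

Fix $\Phi\in C_c^\infty(B_1)$ with $|\nabla\Phi|\le1$ and $\Phi(x)=x_1$ on $B_{1/5}$. For example, mollify $\operatorname{sgn}(x_1)\min(|x_1|,(\frac12-|x|)_+)$.

The equation $\operatorname{Res}n=0$ is
$$\partial_tm=\operatorname{div}((1-m^2)\nabla\vartheta),\qquad\partial_t\vartheta=-m|\nabla\vartheta|^2-\frac{\Delta m}{1-m^2}-\frac{m|\nabla m|^2}{(1-m^2)^2}.$$
Take the initial data $m=0$, $\vartheta=R\Phi(x/R)$. Regard $m$ and $\vartheta/R$ as functions of $(t/R,x/R)$. Their Taylor coefficients in $t/R$ are determined recursively. Those of positive order are bounded in $C_c^\infty(B_1)$ uniformly in $R$, and they vanish on $B_{1/5}$.

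Truncating at a high fixed order gives an admissible texture $\bar n(t)$, $|t|\le T$, with these properties:

- Its residual is $O(\hbar)$ in $C^2$.
- It equals $(\cos x_1,\sin x_1,0)$ on $B_{R/5}$, where $e'=e_3$. It equals $e_1$ outside $B_R$.
- The coefficients of $\mathcal L=\mathcal L_{\bar n}$ are uniformly smooth functions of $(t/R,x/R)$, with $A,A_0=O(T/R)$ and $q=(\nabla\Phi)(x/R)+O(T/R)$.

Write $U=U_{\bar n}$ and $\Pi=\chi(x/R)\chi(-i\nabla)$. For a constant $q_0\in[0,1]$ define the frozen operator
$$\mathcal L^{q_0}\xi=i\big(\Delta\xi+\tfrac12q_0^2(\xi-\bar\xi)\big).$$

**Lemma 3.**

(a) *Suppose $n-\bar n$ and $\partial_t(n-\bar n)$ are $O(1/R)$ in $C^{\nu+4}$ on a time interval. There, for $0\le k\le\nu$,*
$$\|U_n(t,t')f\|_{(k)}\le Ce^{|t-t'|/2}\|f\|_{(k)}.$$

(b) *For all integers $k,l$, uniformly in $x_0$,*
$$\|\langle x-x_0\rangle^lU(t,t')f\|_{H^k}\le C_{k,l}\langle t-t'\rangle^{|l|}e^{|t-t'|/2}\|\langle x-x_0\rangle^lf\|_{H^{k+|l|}}.$$

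(c) *For $t_0\le t\le T$ let $\mathcal T(t)=U(t,t_0)\Pi U(t_0,0)$, and let $q_0=|(\nabla\Phi)(x_0/R)|$. As maps $H^{-2}\to C^k(x_0+B_1)$,*
$$\|\mathcal T(t)-\chi(x_0/R)\chi(-i\nabla)e^{t\mathcal L^{q_0}}\|\le C_kR^{-1/2}e^{t/2},\qquad\|\mathcal T(t)\|\le C_k\hbar^{-1/2}\delta(t).$$

(d) $\|U(t_0,0)^T(1-\Pi^T)f\|_{L^2}\le C\|f\|_{(\nu-16)}$.

*Proof.* (a) Only the $\bar\xi$ term changes the $L^2$ norm, at a rate at most $\frac12+O(T/R)$. The commutators of $\mathcal L_n$ with $(x/R)^\alpha\partial^{\alpha'}$, for $|\alpha|+|\alpha'|\le k$, are bounded by $CR^{-1}\|\cdot\|_{(k)}$. Apply Gronwall's inequality and $T^2/R\to0$.

(b) For $l=0$ and $k\ge0$ argue as in (a). Duality and (9) give $k<0$. Commuting a polynomial weight with $\mathcal L$ lowers its degree and costs at most one derivative. So Duhamel's formula gives $l>0$ by induction, and duality gives $l<0$. The same proof applies to $\mathcal L^{q_0}$.

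(c) The operator $\mathcal L-\mathcal L^{q_0}$ has order one. Its coefficients and their derivatives are $O((T+|x-x_0|)/R)$. Duhamel's formula and (b) with $l=0,-1$ give the first bound.

On the Fourier transform of $(\operatorname{Re}\xi,\operatorname{Im}\xi)$, the frozen propagator is
$$\cosh(\sigma t)+\frac{\sinh(\sigma t)}{\sigma}\begin{pmatrix}0&|k|^2-q_0^2\\-|k|^2&0\end{pmatrix},\qquad\sigma^2=|k|^2(q_0^2-|k|^2).\tag{13}$$
We have $\sigma^2\le|k|^2(1-|k|^2)$. As a function of $|k|$, the right side has a nondegenerate maximum $\frac14$ at $|k|^2=\frac12$. By Laplace's method, the squared norm of (13) has integral over $B_4$ at most $Ce^t(1+t)^{-1/2}$. This gives the second bound.

(d) By (9) it suffices to treat $U(0,t_0)$. Split
$$1-\Pi^T=(1-\chi(x/R))+(1-\chi(-i\nabla))\chi(x/R).$$
The first piece of $f$ vanishes on $B_{3R}$. Using $k$ nested spatial cutoffs, its free Schrödinger evolution is $O((T/R)^k)\|f\|_{H^{k+1}}$ in $H^1(B_R)$. Since $\mathcal L=i\Delta$ outside $B_R$, Duhamel's formula with $k=\nu-17$ bounds this piece.

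Let $\xi(t)$ be the evolution of the second piece, whose Fourier transform initially vanishes on $B_3$. Take nested radial frequency cutoffs $\chi_l$ between $B_2$ and $B_3$. Slow variation of the coefficients gives
$$\|[\chi_l,\mathcal L]\xi\|_{L^2}\le C_lR^{-1}\|\chi_{l+1}\xi\|_{L^2}+O(R^{-\infty})\|\xi\|_{L^2}.$$
Iterating Duhamel's formula shows that the part $\xi_{\rm low}$ with frequencies in $B_2$ is $O(R^{-\infty})\|f\|_{L^2}$. The quadratic form $I=\langle\xi,i\mathcal L\xi\rangle$ satisfies
$$I\ge\tfrac12\|\xi\|_{H^1}^2-C\|\xi_{\rm low}\|_{L^2}^2,\qquad|dI/dt|\le CR^{-1}\|\xi\|_{H^1}^2 .$$
Hence $\|\xi(t)\|_{H^1}\le C\|f\|_{H^1}$. ∎

## 5. The initial state and the proof of the theorem

Let $\sigma(k)=|k|\sqrt{1-|k|^2}$. Take a radial $\chi_1\in C_c^\infty(\{0<|k|<1\})$ equal to $1$ near $|k|^2=\frac12$. Let $\kappa$ be the convolution kernel of the multiplier $(2\delta)^{-1}\chi_1e^{T\sigma}$, multiplied by $\chi(x/\sqrt R)$. This truncation changes the kernel by $O(R^{-\infty})$.

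By Laplace's method we can fix $c_0$ so that
$$\hbar|\kappa|_\varepsilon^2\to\pi S/2,\qquad\|\kappa\|_{H^2}\le C\hbar^{-1/2}.$$

Let $\phi\ge0$ be a fixed smooth radial bump supported in $B_{\delta^2}$, normalized by $\int_\varepsilon\phi=1$. Write $\kappa_x,\phi_x$ for the translates to $x$. Write $\operatorname{Av}$ for the average over lattice points $x\in B_{R/10}$. For such $x$ define, using the frame of $\bar n(0)$,
$$B_x^\pm=s\big(\kappa_x(e_3\mp e)\big),\qquad A_x=s(\phi_xe_3),\qquad W_x^\pm=\tau_{\pm T/\varepsilon^2}(e^{iA_x/\delta}).$$
For a fixed sign the operators $B_x^\pm$ commute, because at each site they involve the same spin component.

Let $\Xi$ be $\Pi$ applied to complex white noise, viewed as a tangent field along $\bar n(0)$. Let $\tilde n$ be the unit vector field in the direction of $\bar n(0)+M\sqrt\hbar\,\Xi$. Let $|\tilde n\rangle$ be the product vector fully polarized along $\tilde n$. Our initial state is
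$$\rho=\mathbb E\,|\tilde n\rangle\langle\tilde n| .$$
Put $G_0=G[\bar n(0)]$.

**Lemma 4.**

(a) $\langle E\rangle_\rho\le CR^d$ *and* $\langle\mathcal E_{\bar n(0)}\rangle_\rho+\langle(G-G_0)^2\rangle_\rho\le R^C\hbar$.

(b) *For tangent $f$,* $\langle s(f)^p\rangle_\rho^{1/p}\le C_M\sqrt\hbar\,|f|_\varepsilon$.

(c) $\|e^{iB_x^\pm}\rho e^{-iB_x^\pm}-\rho\|_1\le C/M+o(1)$.

*Proof.* All moments of $\Xi(y)$ and its derivatives are bounded uniformly in $y$, and $\Xi$ is supported in $B_{4R}$.

(a) The first moments follow by substituting $\tilde n$ for $s$. For the second moment, apply the algebraic identity (2) with $n=\tilde n$ to $|\tilde n\rangle$. The vector $w(F)|\tilde n\rangle$ has squared norm at most $C\hbar|F|_\varepsilon^2$. The vectors $w_x\cdot w_y|\tilde n\rangle$ are orthogonal for distinct bonds and have norm at most $C|\tilde n(x)-\tilde n(y)|^2$. Thus $\mathbb E\|(G-G[\tilde n])|\tilde n\rangle\|^2\le R^C\hbar$. Finally, $\mathbb E|G[\tilde n]-G_0|^2\le R^C\hbar$.

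(b) Given $\Xi$, the terms of $s(f)$ are independent, so Hoeffding's inequality bounds its centred part. Its conditional mean is a Gaussian of variance at most $CM^2\hbar|f|_\varepsilon^2$, plus a remainder of size $R^C\hbar|f|_\varepsilon$ in $L^p$.

(c) To first order, the rotation shifts the white noise by a function of $L^2$ norm at most $C/M$. This changes its law by at most $C/M$ in total variation. The remaining error in each spin direction is $O(C_M\hbar)$ in root mean square. There are $O(R^d/\hbar)$ spins involved, so the product states differ by $o(1)$ on average. ∎

The following estimate is proved in Sections 6 and 7.

**Proposition 5.** *Let $\psi$ be any countably valued random unit vector with $\mathbb E|\psi\rangle\langle\psi|=\rho$. For either sign,*
$$\operatorname{Av}\mathbb E\,\big|\langle\psi,(W_x^\pm-e^{iB_x^\pm})\psi\rangle\big|\le C_M\delta+o(1).$$

**Proof of the theorem.** Put $\Omega=\rho^{1/2}$, and let $\|\cdot\|_2$ be the Hilbert–Schmidt norm. The Powers–Størmer inequality $\|\rho^{1/2}-\rho'^{1/2}\|_2^2\le\|\rho-\rho'\|_1$ [14] and Lemma 4(c) give
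$$\|[e^{iB_x^\pm},\Omega]\|_2^2\le C/M+o(1).$$
Fix a sign and a joint orthonormal eigenbasis $(v_b)$ of the $B_x^\pm$. Let $\psi=\Omega v_b/\|\Omega v_b\|$ with probability $\|\Omega v_b\|^2$. For every bounded $X$,
$$|\langle\Omega e^{iB_x^\pm},X\Omega\rangle_{\rm HS}|\le\mathbb E|\langle\psi,X\psi\rangle|.$$
Take $X=W_x^\pm-e^{iB_x^\pm}$. Expanding the square and using Proposition 5, we get
$$\operatorname{Av}\|W_x^\pm\Omega-\Omega e^{iB_x^\pm}\|_2^2\le C/M+C_M\delta+o(1).\tag{14}$$

Next we replace $A_x$ by the average $\bar A_x$ of $s_y^3$ over $y\in x+\varepsilon\Lambda$. Apply (5) and (4) in a constant frame to the weights of $A_x-\bar A_x$, which sum to zero. The paths have length $O(\delta^2/\varepsilon)$, and $\langle E\rangle\le CR^d$ at all times. So at times $\pm T$,
$$\operatorname{Av}\langle(A_x-\bar A_x)^2\rangle\le C|\Lambda|^{-1}+C\delta^4+o(1).$$
Since $A_x$ and $\bar A_x$ commute, (14) holds for $\bar W_x^\pm=\tau_{\pm T/\varepsilon^2}(e^{i\bar A_x/\delta})$ with the additional error $C\delta^{-2}|\Lambda|^{-1}+C\delta^2$.

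Choose $M$, then $\delta$, then $\Lambda$. For every small $\varepsilon$ there is then an $x$ such that, for both signs,
$$\|\bar W_x^\pm\Omega-\Omega e^{iB_x^\pm}\|_2\le\epsilon_0/4.\tag{15}$$

Drop the index $x$ on $B^\pm$ and $\bar W^\pm$. The Baker–Campbell–Hausdorff formula at each site gives
$$\big\|e^{iB^+}e^{iB^-}-e^{-[B^+,B^-]}e^{iB^-}e^{iB^+}\big\|\le C\sum_y|\hbar\kappa(y)|^3=o(1).$$
By (1),
$$[B^+,B^-]=-\frac{2i\hbar}S\int_\varepsilon\kappa_x(y)^2(1-N_y).$$
The scalar term tends to $-i\pi$. The operator $\hbar\int_\varepsilon\kappa_x^2N_y$ is nonnegative and uniformly bounded, and its expectation tends to zero by Lemma 4(a). Hence $\|\Omega e^{-[B^+,B^-]}+\Omega\|_2\to0$.

Together with (15), this yields
$$\|(\bar W^+\bar W^-+\bar W^-\bar W^+)\Omega\|_2\le\epsilon_0+o(1).$$
Therefore $\|[\bar W^+,\bar W^-]\|\ge2-\epsilon_0-o(1)$.

By translation invariance, this norm equals $\|[\tau_{2T/\varepsilon^2}(u),u]\|$ with $\theta_0=1/(S\delta|\Lambda|)$. The unitary $u$ does not depend on $\varepsilon$. As $\varepsilon\to0$, the continuous function $2T/\varepsilon^2$ takes every large value. The commutator norm is even in time, so the theorem follows. ∎

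## 6. Classical histories

We prove Proposition 5 for the plus sign. The proof on $[-T,0]$ is identical, except that the sign of $\sinh$ in (13) changes.

### The initial interval

For $t\le t_0$, (10) and Lemmas 1(b) and 4(a) give
$$\mathbb E\langle\psi_t,\mathcal E_{\bar n(t)}\psi_t\rangle\le R^Ce^{\lambda t_0}\hbar^{2/3}.\tag{16}$$
Let $f$ be tangent at time $t_0$, and put $f^t=U(t_0,t)^Tf$. We claim that
$$\mathbb E\big|\langle\psi_{t_0},e^{is(f)}\psi_{t_0}\rangle-\langle\psi,e^{is(f^0)}\psi\rangle\big|\le\beta\|f\|_{(8)}.\tag{17}$$
We may assume $\|f\|_{(8)}\le2/\beta$. The derivative of $\langle\psi_t,e^{is(f^t)}\psi_t\rangle$ is
$$i\int_0^1\big\langle e^{-i\theta s(f^t)}\psi_t,\ \big(V(f^t)+s(\partial_tf^t)\big)e^{i(1-\theta)s(f^t)}\psi_t\big\rangle\,d\theta .$$
By Lemma 1(d), both rotated vectors still satisfy (16). The form bound (11) then bounds the left side of (17) by $R^Ce^{(\lambda+1)t_0}\hbar^{2/3}\|f\|_{(8)}$. Since $e^{(\lambda+1)t_0}=\hbar^{-1/20}$, this proves (17).

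### The pointer

After time $t_0$ the fluctuations are much larger than the quantum scale $\sqrt\hbar$, and we can represent them by a random classical path.

Let $\mathcal X$ be the real span of the $\mathbb R^3$-valued eigenfunctions of $\mathcal A$ with eigenvalue at most $R^2$. Its dimension is at most $R^C$. Fix an orthonormal basis $(f_i)$.

**Lemma 6.** *One can define, jointly with $\psi$, a random $C^1$ path $z:[t_0,T]\to\mathcal X$, random states $\omega_t$, and errors $\mathsf e(t)\ge0$ with the following properties.*

(a) *For all $f$ with $\|f\|_{(\nu-16)}\le1$,*
$$\omega_t\big((s(f)-\langle z,f\rangle)^2\big)^{1/2}+|\langle\dot z,f\rangle-\omega_t(V(f))|+|\omega_t(G)-G_0|\le\mathsf e(t).$$

(b) *With probability $1-o(1)$,*
$$\mathsf e(t_0)+\mathsf e(T)+\int_{t_0}^T\mathsf e\,dt+\omega_{t_0}(\mathcal E_{\bar n(t_0)})\le j .$$

(c) *For deterministic $f$ and $t=t_0$,*
$$\mathbb E\Big|\mathbb E[e^{i\langle z(t),f\rangle}\mid\psi]-\langle\psi_t,e^{is(f)}\psi_t\rangle\Big|\le R^C\beta\|f\|_{(\nu-16)}.$$
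*For $t=T$ the same holds with an additional error $o(1)$, uniform in $f$.*

*Proof.* Projecting $f$ onto $\mathcal X$ changes $s(f)$ and $V(f)$ in norm by at most $\varepsilon^{-2}R^{C-\nu}\|f\|_{(\nu-16)}\le\hbar\|f\|_{(\nu-16)}$. So it suffices to treat $f\in\mathcal X$.

Let $\mathsf g$ be an $L^2$-normalized product of identical smooth bumps of width $1/\beta$ in the coordinates of $\mathcal X$. Define
$$\Psi_t(z)=(2\pi)^{-\dim\mathcal X/2}\int_{\mathcal X}e^{i\langle z,f\rangle}\,\mathsf g(f)\,e^{-is(f)}\psi_t\,df .$$
Then $\varrho_t(z)=\|\Psi_t(z)\|^2$ is a probability density. Let $\omega_{t,z}$ be the normalized state of $\Psi_t(z)$. This construction does not alter the evolution of $\psi_t$.

*Form bounds.* Give vectors the norm $\|(1+E)^{1/2}\cdot\|$. On the support of $\mathsf g$ we have $\|f\|_{L^2}\le R^C/\beta$. By Lemma 1(d), these rotations are uniformly bounded in the energy norm.

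By (3), $V(f)$ has form norm at most $R^C\|f\|_{L^2}$. Hence $[G,s(f)]$ has form norm at most $R^C\hbar\|f\|_{L^2}$.

To bound $[V(f),s(f)]$, write the part of $s(f)$ on a bond as
$$\hbar f(x)\cdot(s_x+s_y)+\hbar(f(y)-f(x))\cdot s_y .$$
Commuting with the first term preserves oddness, so (3) applies again. The second term supplies a factor $\varepsilon$. So the form norm of $[V(f),s(f)]$ is at most $R^C\hbar\|f\|_{L^2}^2$. Taylor's formula now gives, in form norm,
$$e^{-is(f)}\varepsilon^{-2}He^{is(f)}=\varepsilon^{-2}H+V(f)+O(R^C\hbar/\beta^2).$$
By Plancherel's theorem, the current $J_i=\langle\Psi_t,V(f_i)\Psi_t\rangle$ satisfies
$$\mathbb E\|\partial_t\varrho+\operatorname{div}J\|_{L^1(\mathcal X)}\le R^C\hbar/\beta^2=R^C\hbar^{\gamma/4}.\tag{18}$$

*Single-time bounds.* Integration by parts in $f$ and (1) give
$$\|(s(f_i)-z_i)\Psi_t\|_{L^2(\mathcal X)}\le R^C(\beta+\hbar/\beta)\le R^C\beta .$$
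Commute $G$ through $e^{-is(f)}$, and use its conservation and Lemma 4(a). This gives
$$\mathbb E\int|\omega_{t,z}(G)-G_0|\,\varrho_t\,dz\le R^C(\sqrt\hbar+\hbar/\beta)\le R^C\beta .$$
By (16) and Lemma 1(d), the mean of $\omega_{t_0,z}(\mathcal E_{\bar n(t_0)})$ is at most $\beta$. Finally,
$$\int e^{i\langle z,f'\rangle}\varrho_t\,dz=\int\overline{\mathsf g(f)}\,\mathsf g(f-f')\,\langle\psi_t,e^{is(f)}e^{-is(f-f')}\psi_t\rangle\,df .$$
By (1), this is within $R^C\beta\|f'\|_{L^2}$ of $\langle\psi_t,e^{is(f')}\psi_t\rangle$.

*Paths.* For $\iota>0$, the vector field $\mathsf v=J/(\varrho+\iota)$ is bounded and Lipschitz in $z$. We have $|J|\le C_\varepsilon\varrho$, and $\nabla J=0$ wherever $\varrho=0$. By dominated convergence, both $J-\varrho\mathsf v$ and its divergence tend to zero in $L^1$ as $\iota\to0$. Choose $\iota$, depending on $\psi$, so that these errors are at most $\hbar$, both after time integration and at $t_0$ and $T$.

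Let $X_t$ be the flow of $\mathsf v$ from time $t_0$. Sample $z_0$ from $\varrho_{t_0}$, and set $z(t)=X_tz_0$ and $\omega_t=\omega_{t,z(t)}$. Where $\varrho$ vanishes, define the state arbitrarily. Differentiating along the flow and using (18), we get
$$\mathbb E\int\sup_t\big|\varrho_t(X_tz_0)\det\nabla X_t(z_0)-\varrho_{t_0}(z_0)\big|\,dz_0=o(1).$$
So the conditional law of $z(T)$ is, in mean, within $o(1)$ of $\varrho_T$ in total variation. This proves (c).

It also shows that, with probability $1-o(1)$, we have $\varrho_t(X_tz_0)\det\nabla X_t\ge\frac12\varrho_{t_0}(z_0)$ for all $t$. Restricted to that event, the law of $z(t)$ is at most $2\varrho_t$. Put
$$\mathsf e=2\hbar+|\omega_t(G)-G_0|+\sum_i\Big[\omega_t\big((s(f_i)-z_i)^2\big)^{1/2}+|\dot z_i-\omega_t(V(f_i))|\Big].$$
Then (a) holds. The single-time bounds and Markov's inequality give (b), because $R^C\beta/j\to0$. ∎

## 7. Following a history to time $T$

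### Step 1. The linear prediction

Let $\zeta$ be the part of $z(t_0)$ tangent to $\bar n(t_0)$. Put
$$v(t)=U(t,t_0)\Pi\zeta .$$
By (17) and Lemma 6(c), for tangent $f$,
$$\mathbb E\Big|\mathbb E[e^{i\langle\zeta,f\rangle}\mid\psi]-\langle\psi,e^{is(f^0)}\psi\rangle\Big|\le R^C\beta\|f\|_{(\nu-16)}.\tag{19}$$
We deduce that, with probability $1-o(1)$,
$$\|\zeta\|_{(-\nu)}\le R^C\delta(t_0),\qquad\|(1-\Pi)\zeta\|_{(-\nu)}\le R^C\beta.\tag{20}$$

Indeed, (19) and Lemmas 3(a) and 4(b) give $|1-\mathbb Ee^{i\langle\zeta,f\rangle}|\le b\|f\|_{(\nu-16)}$ with $b=R^C\delta(t_0)$. The truncation inequality for characteristic functions then gives
$$\mathbb P(|\langle\zeta,f\rangle|>y)\le Cb\|f\|_{(\nu-16)}/y .$$
Let $(h_i)$ be the eigenbasis of $\mathcal A$, normalized in $\|\cdot\|_{(\nu)}$. The eigenvalues are $1+(2|\alpha|+d)/R$, so $\sum_i\|h_i\|_{(\nu-16)}^{1/2}\le CR^d$. A union bound with thresholds $bR^{d+1}\|h_i\|_{(\nu-16)}^{1/2}$ proves the first estimate in (20). The second follows in the same way from Lemma 3(d), with $b=R^C\beta$.

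Let $\mathcal G$ be the event on which (20) and Lemma 6(b) hold. We next show that
$$\mathbb E\,1_{\mathcal G}|\partial^\alpha v(t,x)|^p\le C_{M,\alpha}\,\delta(t)^p.\tag{21}$$
Let $X$ be the real or imaginary part of $\partial^\alpha v(t,x)/\delta(t)$. By Lemma 3(b,c), $X=\langle\zeta,f\rangle$ with
$$\|f\|_{(\nu)}\le R/\delta(t_0),\qquad\|f^0\|_{H^2}\le C_\alpha\hbar^{-1/2}.$$
So on $\mathcal G$ we have $|X|\le B:=R^C$. Apply (19) to each term of the trigonometric polynomial $(B\sin(X/B))^p$. This gives
$$\mathbb E1_{\mathcal G}X^p\le C\,\mathbb E(B\sin(X/B))^p\le C\langle s(f^0)^p\rangle_\rho+R^{Cp}\hbar^{3\gamma/8}.$$
Lemma 4(b) proves (21), provided $\eta$ is small.

### Step 2. A nonlinear reference texture

The field $v(T)$ is small on average, but it can be large at rare places. We build a reference texture with a cutoff at those places.

Put $\delta_*(t)=\delta e^{-(T-t)/3}$. For large fixed integers $k_*,l_*$ and $y\in\mathbb Z^d$, define
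$$g_y=\sup_{t_0\le t\le T}\frac{\|v(t)\|_{C^{k_*}(y+B_2)}}{\delta_*(t)},\qquad g(x)=\sum_y\langle x-y\rangle^{-l_*}g_y,\qquad\Gamma=1+R^{-d}\int g^p .$$
Then $|\partial^\alpha g|\le C_\alpha g$ and $g(x)\le C\langle x-x'\rangle^{l_*}g(x')$.

We have $\delta(t)/\delta_*(t)\le e^{-(T-t)/6}(1+T-t)^{1/4}$. So (21), the equation for $v$, and Sobolev embedding on unit space-time cells give $\mathbb E1_{\mathcal G}g_y^p\le C_M$.

On $\mathcal G$, Lemma 3(b) gives $g_y\le R^C$ everywhere. It also gives $g_y\le C_kR^C|y|^{-k}$ for $|y|\ge5R$ and every $k$. Consequently $g\le\hbar$ outside $B_{6R}$ if $l_*$ is large, and
$$\mathbb E1_{\mathcal G}\Gamma\le C_M.\tag{22}$$
Shrink $\mathcal G$ by requiring $\Gamma\le R$. Its probability is still $1-o(1)$, and on it $g\le CR$. From now until (29), fix a history in $\mathcal G$.

For a tangent field $\xi$ put $n=\sqrt{1-|\xi|^2}\,\bar n+\xi$. The part of $\operatorname{Res}n$ tangent to $\bar n$ is
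$$\operatorname{Res}\bar n+\partial_t\xi-\mathcal L\xi-\mathcal N(\xi).$$
Here $\mathcal N$ is a smooth function of $(\xi,\nabla\xi,\nabla^2\xi)$ that vanishes to second order and has uniformly smooth coefficients. Since $\operatorname{Res}n\perp n$, this part controls the whole residual when $\xi$ is small.

Set $v_1=v$. For $2\le l<p$ solve
$$\partial_tv_l=\mathcal Lv_l+\mathcal N_l,\qquad v_l(t_0)=0,$$
where $\mathcal N_l$ is the coefficient of $\theta^l$ in $\mathcal N(\sum_{i<l}\theta^iv_i)$. We claim that
$$|\partial^\alpha v_l(t,x)|\le C(\delta_*(t)g(x))^l\qquad(|\alpha|\le\nu+10).$$
This follows by induction from Duhamel's formula and Lemma 3(b), with the weight $\langle\cdot-x\rangle^{-ll_*-2}$. The time integrals are uniformly bounded because $l/3>1/2$. Each step loses finitely many derivatives, which a large $k_*$ covers.

Define the reference texture $n$ by
$$\xi=\chi(\delta_*g/c)\,\chi(x/2R)\sum_{l<p}v_l .$$
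The fields $n-\bar n$ and $\partial_t(n-\bar n)$, with their first $\nu+4$ derivatives, are bounded by $C\min(c,\delta_*g)$ with $C$ independent of $c$. Fix $c$ so small that $n$ is admissible.

Where the first cutoff equals $1$, Taylor's formula bounds the residual and its first two derivatives by $C(\delta_*g)^p+C\hbar$. Elsewhere the same bound is trivial, since $\delta_*g\ge c$. Thus
$$r(t)\le CR^d\Gamma\delta_*(t)^p+R^C\hbar,\qquad|\xi-v|\le C(\delta_*g)^2\ \text{ on }B_{6R}.\tag{23}$$

### Step 3. Stability at the sharp rate

Define $T_1$ by $\delta_*(T_1)=R^{-2}$. Then $t_0<T_1$ and $T-T_1\le6\log R$. On $[t_0,T_1]$ we have $\delta_*g\le C/R$, so Lemma 3(a) applies to $n$. Put
$$\mathsf d(t)=G_0-G[n]+\langle z,F\rangle-\int_\varepsilon n\cdot F,$$
$$Y(t)=\sup\{|\langle z(t),f\rangle|:\ f\perp n(t),\ \|f\|_{(\nu)}\le1\}.$$
Lemmas 6(a) and 1(b) give, on all of $[t_0,T]$,
$$|\mathsf d-\omega_t(D_n)|+|\dot{\mathsf d}-\omega_t(\dot D_n)|\le R^C\mathsf e,\qquad\omega_t(\mathcal E_n)\le2\mathsf d_++R^C(\mathsf e+j).\tag{24}$$

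We first check that $\mathsf d_+(t_0)+Y(t_0)\le R^Cj$. At time $t_0$ we have $\xi=v=\Pi\zeta$, which has size $R^C\delta(t_0)$, and $\delta(t_0)^2\le j$. So the bound on $\mathsf d_+$ follows from Lemmas 1(b,d) and 6(b).

For $Y$, write $f\perp n$ as $f'+b\bar n$ with $f'\perp\bar n$. Then $b=-f'\cdot v/\sqrt{1-|v|^2}$. By (20),
$$\langle z,f'\rangle=\langle v,f'\rangle+O(R^Cj).$$
By Lemma 6, and Poisson summation for the lattice sum,
$$\langle z,b\bar n\rangle=\int_\varepsilon b+O(R^Cj)=-\langle v,f'\rangle+O(R^Cj).$$
The main terms cancel, as required.

Put $Z(t)=je^{(t-t_0)/2}+\delta_*(t)^p$. The function $e^{-t/2}Z(t)$ is increasing. On $[t_0,T_1]$,
$$Z\le R\hbar^{\gamma/4}+R^{-2p}\le2R^{-2p}.$$
Differentiate $\langle z(t'),U_n(t,t')^Tf\rangle$ in $t'$. Using (11), (23), (24) and Lemmas 3(a) and 6, we obtain
$$Y(t)\le R^C\Big(Z(t)+\int_{t_0}^te^{(t-t')/2}\,\mathsf d_+(t')\,dt'\Big).\tag{25}$$

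Next apply Lemma 1(c) with a smooth bump of fixed radius $r_0$. The first two components of $\bar u(x)$ have the form $s(f)$ with $f\perp n$. The third has mean bounded by $C_{r_0}\omega_t(N)$. All three are uniformly bounded, and Lemma 6(a) controls their variances. Hence
$$\omega_t(N')\le Cr_0^2\,\omega_t(K)+R^C(Y^2+\mathsf d_+^2+\mathsf e+j).$$
Insert this in the first bound of (10). For $r_0$ small, depending only on $d,S$, Young's inequality gives
$$\dot{\mathsf d}\le\tfrac12\mathsf d_++R^C(Y^2+\mathsf d_+^2+\mathsf e+Z).\tag{26}$$

As long as $Y^2+\mathsf d_+^2\le Z$, inequality (26) gives $\mathsf d_+\le R^CZ$, and then (25) gives $Y\le R^CZ$. For $p$ large these imply $Y^2+\mathsf d_+^2\le Z/2$. By continuity the bounds persist up to $T_1$, so
$$\mathsf d_+(T_1)\le R^{C-2p}.\tag{27}$$

### Step 4. The last interval

On $[T_1,T]$ use the second bound of (10), which gives
$$\dot{\mathsf d}\le\lambda\mathsf d_++Cr+R^C(\mathsf e+j).$$
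The constant $\lambda$ does not depend on $p$, so we may take $p>3\lambda+4$. By (23) and (27),
$$\mathsf d_+(T)\le R^{6\lambda+C-2p}+CR^d\Gamma\delta^p .$$
For $p$ large, (24) therefore yields
$$\omega_T(\mathcal E_n)\le CR^d\Gamma\delta^4+o(1).\tag{28}$$

We have $|\omega_T(s_y)-n(y)|\le C\omega_T(N_y)^{1/2}$, and $n^3=\operatorname{Im}\xi$ on $B_{R/5}$. Combining (28), (23) and Lemma 6 gives
$$\operatorname{Av}\Big|\langle z(T),\phi_xe_3\rangle-\int\phi_x\operatorname{Im}v(T)\Big|\le C\Gamma\delta^2+o(1).\tag{29}$$

### Step 5. Proof of Proposition 5

Define the deterministic test function $f_x$ by $\langle\zeta,f_x\rangle=\delta^{-1}\int\phi_x\operatorname{Im}v(T)$. By Lemma 3(b), $\|f_x\|_{(\nu)}\le R/\delta(t_0)$. So the error in (19) is $o(1)$ for $f_x$.

Apply Lemma 6(c) at time $T$, then (29) and (22), and then (19). The complement of $\mathcal G$ contributes $o(1)$, because the exponentials are bounded. We obtain
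$$\operatorname{Av}\mathbb E\big|\langle\psi,(W_x^+-e^{is(f_x^0)})\psi\rangle\big|\le C_M\delta+o(1).$$

It remains to identify $f_x^0$. Use Lemma 3(c) and (13) with $q_0=1$. Up to $o(\hbar^{-1/2})$ in $H^2$, its components along $(e,e_3)$ have Fourier transform
$$\delta^{-1}\chi(k)\,\hat\phi_x(k)\Big(-|k|^2\frac{\sinh\sigma T}{\sigma},\ \cosh\sigma T\Big).$$
As $T\to\infty$ this concentrates on $|k|^2=\frac12$. There $|k|^2/\sigma=1$ and $\hat\phi=1+O(\delta^2)+o(1)$. Hence
$$|f_x^0-\kappa_x(e_3-e)|_\varepsilon\le(C\delta^2+o(1))\,\hbar^{-1/2}.$$
For bounded self-adjoint $X,X'$, Duhamel's formula gives
$$\|(e^{iX}-e^{iX'})\psi\|\le\|(X-X')\psi\|+\|[X,X']\| .$$
By Lemma 4(b) and (1), replacing $e^{is(f_x^0)}$ by $e^{iB_x^+}$ therefore costs at most $C_M\delta^2+o(1)$. This proves Proposition 5 and completes the proof of the theorem. ∎

**Remark.** The essential use of $d\le3$ is that the short-distance error in Lemma 1 is smaller, by a power of $\varepsilon$, than the fluctuation amplitude $\varepsilon^{d/2}$. For $d\ge4$ that error is of order $\varepsilon^2$, and this method would need quantum corrections to the modulated energy.
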